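\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Hfat}{\mathbf{H}}
\newcommand{\br}[1]{\{#1\}}
\newcommand{\re}{\operatorname{Re}}

\title[Exotic Polynomial Symplectic Forms]{Exotic Polynomial Symplectic Forms \\ On Affine Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

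\begin{abstract}
Every holomorphic symplectic form has local Darboux coordinates.
We show that a symplectic form on $\CC^{2n}$ with polynomial coefficients need not have global holomorphic ones, in every dimension $2n\geq 4$.
The examples fill pencils through the standard form. They are obtained by adding exterior products of commuting Hamiltonian vector fields, as in Fairon's construction for quiver varieties, but with incomplete flows.
A Schwarz lemma for Poisson brackets shows that they stay non-standard after stabilization, and that they are not compatible with any complete hyperk\"ahler metric.
For an explicit family, we prove that holomorphic Poisson maps from algebraic varieties are algebraic, and we find all isomorphisms.
This yields moduli of arbitrarily large dimension, and polynomial symplectic forms whose only holomorphic automorphism is the identity.
\end{abstract}

\maketitle

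\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Geometric perspective}

Give the affine space $\CC^{2n}$ the coordinates $x_1,y_1,\ldots,x_n,y_n$. A \emph{polynomial symplectic form} is a closed non-degenerate $2$-form whose coefficients are polynomials in these coordinates. The basic example is the standard form
\[
\omega_0=\sum_{i=1}^n \dd x_i\wedge \dd y_i\,.
\]
We call a polynomial symplectic form \emph{exotic} if it is not the pullback of $\omega_0$ by any biholomorphism of $\CC^{2n}$, that is, if it has no global holomorphic Darboux coordinates.
Neither cohomology nor volume can detect this. Such a form is exact, and its top power is a constant multiple of $\omega_0^n$ because a polynomial without zeros is constant. In particular, there is no exotic form for $n=1$.

Uniqueness of a complex symplectic structure is known in several situations. It holds locally by Darboux's theorem, recently extended to symplectic singularities in \cite[Appendix~A]{XZG}. It holds globally for forms of a given nonzero weight on a conical variety, by Namikawa \cite{Nam}.
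In the opposite direction, Gromov found exotic symplectic structures on $\RR^{2n}$ \cite{Gr}, and Forstneri\v{c} found non-standard holomorphic contact structures on $\CC^{2n+1}$ \cite{Fo17} (see also \cite{BMU}). The latter come from Fatou--Bieberbach maps, so their coefficients are transcendental.
These results leave the global Darboux problem for affine space: \emph{is there an exotic polynomial symplectic form?}
To our knowledge it was open for every $n\geq 2$.\footnote{It is much easier to find forms which are inequivalent to $\omega_0$ under \emph{polynomial} automorphisms, and we do not claim this as new. See Remark~\ref{Rem:Torus}.}

Our starting point is an idea of Fairon \cite{Fa}, which goes back to \cite{FF}.
To show that the Poisson structure of a (multiplicative) quiver variety is not unique, he adds to it exterior products of the generators of a torus action. The inverse $2$-form is then corrected by products of differentials of the moment map.
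On $\CC^{2n}$, his formula reads
\begin{equation} \label{Eq:omega}
\omega_z=\omega_0+\sum_{i<j} z_{ij}\,\dd H_i\wedge \dd H_j
\end{equation}
with $H_i=x_iy_i$, where $z=(z_{ij})$ is a skewsymmetric matrix.
These forms are not exotic, since the torus action itself provides Darboux coordinates.
However, non-degeneracy of \eqref{Eq:omega} only requires the $H_i$ to Poisson commute, and their flows need not define a group action.
We choose flows that escape to infinity in finite time, namely those of
\begin{equation} \label{Eq:H}
H_i=q_i(x_i)\,p_i(y_i)\,,\qquad 1\leq i\leq n,
\end{equation}
for suitable polynomials $q_i,p_i$ in one variable. Our first result is proved in \S\ref{ss:Global}.

\begin{thmA} \label{Thm:Main1}
Let $n\geq 2$. Assume that each $q_i$ has at least two distinct roots and that each $p_i$ is nonconstant.
Then $\omega_z$ is a polynomial symplectic form with $\omega_z^n=\omega_0^n$ for every $z$. If $z\neq 0$, the following hold.
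\begin{enumerate}
\item There is no holomorphic Poisson map $(\CC^{2N},\omega_0)\to(\CC^{2n},\omega_z)$ for any $N$. Thus $\omega_z$ is exotic, and no product of $(\CC^{2n},\omega_z)$ with a holomorphic symplectic manifold is isomorphic to a standard affine space.
\item The Poisson bivector of $\omega_z$ is unbounded in every complete K\"ahler metric on $\CC^{2n}$ with Ricci curvature bounded below. Thus $\omega_z$ is not the holomorphic symplectic form of a complete hyperk\"ahler metric.
\end{enumerate}
\end{thmA}

The simplest example is the following form on $\CC^4$, where $t\neq0$:
\begin{equation} \label{Eq:Simplest}
\dd x_1\wedge \dd y_1+\dd x_2\wedge \dd y_2+t\,\dd\big(x_1(1-x_1)y_1\big)\wedge \dd\big(x_2(1-x_2)y_2\big)\,.
\end{equation}
Part (2) contrasts with the compact case, where every holomorphic symplectic K\"ahler manifold is hyperk\"ahler \cite{Be}. Here the flat metric is complete and Ricci-flat with the correct volume form, so the obstruction lies in the symplectic form alone.

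\subsection*{Algebraic perspective}

Once exotic forms exist, one wants to tell them apart. Comparing degrees is not enough, because the equivalences may be transcendental. The standard structure has a vast group of holomorphic automorphisms \cite{Fo96}. For $n\geq 3$ it even has non-injective polynomial self-maps, obtained by cotangent lift from Alp\"oge's counterexample to the Jacobian conjecture (see \cite{Gao}).
Our second result shows that none of this flexibility survives the deformation.

Call the data $(\Hfat,z)$, with $\Hfat=(H_1,\ldots,H_n)$ as in \eqref{Eq:H} and $n\geq 2$, \emph{admissible of degree $d$} if
\begin{itemize}
\item all $q_i$ and $p_i$ have simple roots and degree at least $2$;
\item $\deg H_i=d$ for all $i$;
\item $z_{ij}\neq 0$ for all $i\neq j$.
\end{itemize}
Write $M(\Hfat,z)=(\CC^{2n},\omega_z)$.
There are some evident isomorphisms $M(\Hfat,z)\to M(\Hfat',z')$. Take a permutation $\sigma$, affine maps $A_i$ of $\CC^2$ of determinant $1$, and $c_i\in\CC^\times$ such that
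\begin{equation} \label{Eq:Elem}
H'_{\sigma(i)}\circ A_i=c_i H_i\,,\qquad z_{ij}=c_ic_j\,z'_{\sigma(i)\sigma(j)}\,.
\end{equation}
The map whose $\sigma(i)$-th component is $A_i(x_i,y_i)$ is then symplectic. We call it \emph{elementary}.

\begin{thmA} \label{Thm:Main2}
Let $M=M(\Hfat,z)$ and $M'=M(\Hfat',z')$ be given by admissible data on $\CC^{2n}$.
\begin{enumerate}
\item Every holomorphic Poisson map from a smooth quasi-projective Poisson variety to $M$ is algebraic.
\item Every holomorphic symplectomorphism $M\to M'$ is elementary.
\item If $M\times(\CC^{2k},\omega_0)$ and $M'\times(\CC^{2k},\omega_0)$ are holomorphically symplectomorphic for some $k$, then so are $M$ and $M'$.
\end{enumerate}
Consequently, for each $n\geq2$, polynomial symplectic forms on $\CC^{2n}$ have holomorphic moduli of arbitrarily large dimension, and some have no holomorphic automorphism other than the identity.
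\end{thmA}

Part (1) is proved in \S\ref{ss:Alg}, parts (2) and (3) in \S\ref{ss:Iso}, and the consequences in \S\ref{ss:Moduli}.

Both theorems rest on one computation. The deformation makes the bracket $\br{x_i,x_j}$ nonzero and divisible by $q_i(x_i)q_j(x_j)$. The size of this bracket in the Poincar\'e metric of a twice punctured plane then satisfies a differential inequality.
We exploit it by the curvature method of Ahlfors \cite{Ah38}, as developed by Carlson--Griffiths \cite{CG} and Yau \cite{Ya78}. The new point is to apply that method to a Poisson bracket, which can be done in any dimension and without any omitted values.

All equivalences in this paper are holomorphic. We make no claim about the real symplectic form $\re\omega_z$ up to diffeomorphism.

\medskip

\noindent\textbf{Layout.} Section~\ref{S:Rem} fixes conventions and states the three classical results that we use.
The pencil is built in Section~\ref{S:Pencil}, where we also isolate the property of its brackets that matters.
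Section~\ref{S:Schwarz} contains the Schwarz lemma and the proof of Theorem~\ref{Thm:Main1}.
In Section~\ref{S:Class}, the same estimate is applied to the classification, which gives Theorem~\ref{Thm:Main2}.

\section{Standard structures and classical tools} \label{S:Rem}

\subsection{Notation}

Manifolds and varieties are complex, smooth and connected. Symplectic and Poisson structures are holomorphic, and they are algebraic when the underlying space is called a variety.

For vector fields $X,Y$, we set $(X\wedge Y)(\dd f,\dd g)=X(f)Y(g)-Y(f)X(g)$.
On a symplectic manifold $(M,\omega)$, the Hamiltonian vector field $X_f$ and the Poisson bivector $\pi$ are defined by
\[
\iota_{X_f}\omega=\dd f\,,\qquad \br{f,g}=\pi(\dd f,\dd g)=X_g(f)\,.
\]
For $\omega_0$, this gives $\pi_0=\sum_i\partial_{x_i}\wedge\partial_{y_i}$ and $X_f=\sum_i(\partial_{y_i}f\,\partial_{x_i}-\partial_{x_i}f\,\partial_{y_i})$.

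A holomorphic map $F:(Y,P)\to(M,\pi)$ is \emph{Poisson} if $\dd F$ sends $P$ to $\pi$ at every point. If $\pi$ is non-degenerate, then $F$ is a submersion, since the image of $\dd F$ contains the image of $\pi$.
For symplectic manifolds of equal dimension, a map is Poisson exactly when it pulls back one form to the other.

\subsection{K\"ahler geometry}

Let $Y$ be a K\"ahler manifold with Riemannian Laplacian $\Delta$. For a holomorphic function $f$, put $|\dd f|=|\nabla\re f|$.
The real and imaginary parts of $f$ are harmonic, and their gradients are orthogonal and of equal length. Hence, for a smooth real function $\varphi$ on an open subset of $\CC$,
\begin{equation} \label{Eq:Chain}
\Delta(\varphi\circ f)=(\Delta\varphi)(f)\,|\dd f|^2\,.
\end{equation}
The pointwise norm $|P|$ of a holomorphic bivector is the least number such that $|P(\dd f,\dd g)|\leq|P|\,|\dd f|\,|\dd g|$ for all holomorphic germs $f,g$. In the Euclidean metric, $|\pi_0|=1$.

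\begin{theorem}[Omori--Yau, \cite{Om,Ya75}] \label{Thm:OY}
Let $\phi$ be a $C^2$ function, bounded above, on a complete Riemannian manifold with Ricci curvature bounded below. Then there are points $a_k$ such that
\[
\phi(a_k)\to\sup\phi\,,\qquad |\nabla\phi(a_k)|\to0\,,\qquad \limsup_k\Delta\phi(a_k)\leq0\,.
\]
\end{theorem}

\subsection{The twice punctured plane}

Let $\lambda(w)|\dd w|$ be the Poincar\'e metric of curvature $-1$ on $\CC\setminus\{0,1\}$.

\begin{theorem}[{\cite[Chapter~1]{Ah73}}] \label{Thm:Poinc}
We have $\Delta\log\lambda=\lambda^2$. The function $\lambda(w)\,|w-a|\,\big|\log|w-a|\big|$ lies between two positive constants near $w=a$, for $a=0,1$. The same holds for $\lambda(w)\,|w|\log|w|$ near infinity.
\end{theorem}

Set $\rho(w)=|w(1-w)|\,\lambda(w)$. By Theorem~\ref{Thm:Poinc}, $\rho$ extends continuously to $\CC$ with $\rho(0)=\rho(1)=0$. Moreover, $\rho^3/|w(1-w)|$ tends to infinity at $0$, $1$ and $\infty$. So there is $C_0>0$ such that
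\begin{equation} \label{Eq:rho}
|w(1-w)|\leq C_0\,\rho(w)^3\qquad\text{for all }w\in\CC\,.
\end{equation}
We also need the several variable form of Picard's great theorem. It is the case of the modular curve of level $2$ in Borel's extension theorem.

\begin{theorem}[{\cite[Theorem~3.10]{Bo}}] \label{Thm:Borel}
Every holomorphic map from a smooth quasi-projective variety to $\CC\setminus\{0,1\}$ is algebraic.
\end{theorem}

\section{The symplectic pencil and its variants} \label{S:Pencil}

\subsection{General framework}

Let $(M,\omega)$ be a symplectic manifold of dimension $2n$ with bivector $\pi$. Let $H_1,\ldots,H_\ell$ be functions with $\br{H_i,H_j}=0$, and write $X_i=X_{H_i}$. For a skewsymmetric $\ell\times\ell$ matrix $z$, put
\begin{equation} \label{Eq:Pencil}
\omega_z=\omega+\sum_{i<j}z_{ij}\,\dd H_i\wedge\dd H_j\,,\qquad
\pi_z=\pi-\sum_{i<j}z_{ij}\,X_i\wedge X_j\,.
\end{equation}
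The next statement is Fairon's pencil \cite[\S3.3.4]{Fa}, with the torus action removed from the hypotheses. The bivector is a twist in the sense of \cite{LM}. The change of $2$-form is also familiar from the theory of Lagrangian fibrations \cite{Du}.

\begin{proposition} \label{Pr:Pencil}
For every $z$, the form $\omega_z$ is symplectic with Poisson bivector $\pi_z$, and $\omega_z^n=\omega^n$.
\end{proposition}
\begin{proof}
The form is closed. In Appendix~\ref{App}, we check that it is non-degenerate with bivector $\pi_z$.
At a fixed point of $M$, the ratio $\omega_{tz}^n/\omega^n$ is therefore a polynomial in $t\in\CC$ without zeros. It equals $1$ at $t=0$, hence for all $t$.
\end{proof}

\subsubsection{Complete flows}

The pencil can only give something new if the flows are incomplete.

\begin{lemma} \label{Lem:Complete}
If $X_1,\ldots,X_\ell$ are complete, then $\omega_z=\Phi^\ast\omega$ for a biholomorphism $\Phi$ of $M$.
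\end{lemma}
\begin{proof}
The joint flow $\varphi:\CC^\ell\times M\to M$ preserves $\omega$ and each $H_j$. Since $\omega(X_i,X_j)=0$, we have $\varphi^\ast\omega=\omega+\sum_j\dd s_j\wedge\dd H_j$, where $s_j$ are the time variables.
Put $s_j(a)=\sum_{i<j}z_{ij}H_i(a)$ and $\Phi(a)=\varphi(s(a),a)$. Then $\Phi^\ast\omega=\omega_z$. The inverse of $\Phi$ is $a\mapsto\varphi(-s(a),a)$.
\end{proof}

\begin{remark} \label{Rem:Torus}
For $H_i=x_iy_i$, the forms $\omega_z$ are those of \cite{Fa} for the quiver with one vertex and $n$ loops, in dimension one. They are holomorphically standard by Lemma~\ref{Lem:Complete}.
They are not algebraically standard if $z\neq0$. Indeed $\br{x_i,x_j}_z=-z_{ij}x_ix_j$, whereas the bracket of $\pi_0$ lowers degrees by two. Distinctions of this kind between Weyl and log-canonical brackets are well known, see \cite{GL}.
\end{remark}

\subsubsection{The trick: brackets that vanish on two levels}

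\begin{definition}
Two holomorphic functions $f_1,f_2$ on a Poisson manifold form a \emph{hyperbolic pair} if $\br{f_1,f_2}$ is not identically zero and
\begin{equation} \label{Eq:Hyp}
\br{f_1,f_2}=Q\,G\,,\qquad Q:=f_1(1-f_1)\,f_2(1-f_2)\,,
\end{equation}
for some holomorphic function $G$.
\end{definition}

The functions $f_1,f_2$ are allowed to take the values $0$ and $1$, and they do so in our examples.

\begin{lemma} \label{Lem:Pull}
The pullback of a hyperbolic pair on a symplectic manifold by a Poisson map is a hyperbolic pair.
\end{lemma}
\begin{proof}
The identity \eqref{Eq:Hyp} pulls back. The map is a submersion, hence open, so the pullback of a nonzero holomorphic function is nonzero.
\end{proof}

\subsection{Case of affine space}

Take $M=\CC^{2n}$, $\omega=\omega_0$ and the Hamiltonians \eqref{Eq:H}. They commute because they depend on disjoint pairs of variables. Writing a dot for the derivative of a polynomial in one variable, we have
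\[
X_i=q_i(x_i)\,\dot p_i(y_i)\,\partial_{x_i}-\dot q_i(x_i)\,p_i(y_i)\,\partial_{y_i}\,.
\]
By Proposition~\ref{Pr:Pencil}, $\br{x_i,y_i}_z=1$, and for $i\neq j$,
\begin{subequations} \label{Eq:Br}
\begin{align}
\br{x_i,x_j}_z&=-z_{ij}\,q_i(x_i)\,\dot p_i(y_i)\;q_j(x_j)\,\dot p_j(y_j)\,, \label{Eq:Brxx}\\
\br{y_i,y_j}_z&=-z_{ij}\,\dot q_i(x_i)\,p_i(y_i)\;\dot q_j(x_j)\,p_j(y_j)\,, \label{Eq:Bryy}\\
\br{x_i,y_j}_z&=\phantom{-}z_{ij}\,q_i(x_i)\,\dot p_i(y_i)\;\dot q_j(x_j)\,p_j(y_j)\,.
\end{align}
\end{subequations}

\begin{proposition} \label{Pr:Pairs}
Suppose $z_{ij}\neq0$.
\begin{enumerate}
\item Under the hypotheses of Theorem~\ref{Thm:Main1}, there are nonconstant affine functions of $x_i$ and of $x_j$ that form a hyperbolic pair for $\pi_z$.
\item If $(\Hfat,z)$ is admissible, the same holds for $y_i$ and $y_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\alpha\neq\beta$ be roots of $q_i$ and put $f_1=(x_i-\alpha)/(\beta-\alpha)$. Then $f_1(1-f_1)$ divides $q_i(x_i)$. Define $f_2$ from $q_j$ in the same way.
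The bracket $\br{f_1,f_2}_z$ is a nonzero constant times \eqref{Eq:Brxx}, which is a nonzero polynomial divisible by $Q$. Part (2) follows from \eqref{Eq:Bryy} in the same way.
\end{proof}

\subsection{A variant for products}

Affine space plays no special role in the construction.

\begin{proposition} \label{Pr:Prod}
Let $M_1,M_2$ be affine symplectic varieties of positive dimension, and let $\omega$ be the product form on $M_1\times M_2$. There is an exact algebraic $2$-form $\varpi$ such that $\omega+t\varpi$ is symplectic for all $t\in\CC$, and has a hyperbolic pair for all $t\neq0$.
\end{proposition}
\begin{proof}
Choose regular functions $f_i,g_i$ on $M_i$ with $\br{f_i,g_i}\neq0$. Put $H_i=f_i(1-f_i)g_i$ and $\varpi=\dd H_1\wedge\dd H_2$.
Then $X_i(f_i)=f_i(1-f_i)\br{f_i,g_i}$. By Proposition~\ref{Pr:Pencil}, the bracket of $f_1$ and $f_2$ for $\omega+t\varpi$ equals $-t\,Q\,\br{f_1,g_1}\br{f_2,g_2}$.
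\end{proof}

\section{Hyperbolic origin of the obstruction} \label{S:Schwarz}

In this section, $(f_1,f_2)$ is a hyperbolic pair on a Poisson manifold $(Y,P)$, with $Q$ and $G$ as in \eqref{Eq:Hyp}. Define
\begin{equation} \label{Eq:Theta}
\Theta=|G|\,\rho(f_1)\,\rho(f_2)\,.
\end{equation}
This function is continuous on $Y$, and it is positive exactly where $\br{f_1,f_2}\neq0$. On that nonempty open set, $f_1$ and $f_2$ avoid $0$ and $1$, so $\Theta$ is smooth and
\begin{equation} \label{Eq:Theta2}
\Theta=|\br{f_1,f_2}|\,\lambda(f_1)\,\lambda(f_2)\,.
\end{equation}
The inequality \eqref{Eq:rho} gives, on all of $Y$,
\begin{equation} \label{Eq:QG}
|Q\,G^3|\leq C_0^2\,\Theta^3\,.
\end{equation}

\subsection{A Schwarz lemma for Poisson brackets}

\begin{lemma} \label{Lem:Ineq}
Fix a K\"ahler metric on $Y$ and suppose $|P|\leq A$. Wherever $\Theta>0$, we have
\[
\Delta\log\Theta\geq\frac{2}{A}\,\Theta\,.
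\]
\end{lemma}
\begin{proof}
The function $\log|\br{f_1,f_2}|$ is harmonic on this set. By \eqref{Eq:Theta2}, \eqref{Eq:Chain} and Theorem~\ref{Thm:Poinc},
\[
\Delta\log\Theta=\lambda(f_1)^2|\dd f_1|^2+\lambda(f_2)^2|\dd f_2|^2\geq2\,\lambda(f_1)\lambda(f_2)\,|\dd f_1|\,|\dd f_2|\,.
\]
It remains to use $|\br{f_1,f_2}|\leq A\,|\dd f_1|\,|\dd f_2|$.
\end{proof}

\begin{proposition} \label{Pr:Local}
Suppose that $Y$ is an open subset of $\CC^m$ containing the closed ball of centre $a$ and radius $R$. If $|P|\leq A$ on this ball for the Euclidean metric, then
\[
\Theta(a)\leq\frac{4mA}{R^2}\,.
\]
\end{proposition}
\begin{proof}
We may assume $\Theta(a)>0$. Let $r$ be the distance to $a$. The continuous function $h=(R^2-r^2)^2\,\Theta$ vanishes on the boundary of the ball, so it has a positive maximum at an interior point $b$. In real dimension $2m$,
\[
-\Delta\log(R^2-r^2)=\frac{4m}{R^2-r^2}+\frac{4r^2}{(R^2-r^2)^2}\leq\frac{4mR^2}{(R^2-r^2)^2}\,.
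\]
At $b$, Lemma~\ref{Lem:Ineq} therefore gives
\[
0\geq\Delta\log h\geq\frac2A\,\Theta-\frac{8mR^2}{(R^2-r^2)^2}\,.
\]
This says $h(b)\leq4mAR^2$. Since $R^4\,\Theta(a)=h(a)\leq h(b)$, the claim follows.
\end{proof}

\subsection{Global consequences} \label{ss:Global}

\begin{theorem} \label{Thm:Liouville}
Let $Y$ be a complete K\"ahler manifold with Ricci curvature bounded below, and let $P$ be a bounded Poisson structure on $Y$. Then $(Y,P)$ has no hyperbolic pair.
\end{theorem}
\begin{proof}
Suppose that there is one, and let $|P|\leq A$. Choose $u_0\in\RR$ with $e^{u_0}<\sup\Theta\leq\infty$. Choose a smooth nondecreasing function $\chi$ on $\RR$ which is constant on $(-\infty,u_0-1]$ and equals $-e^{-u/2}$ for $u\geq u_0$.

Put $u=\log\Theta$ and $\phi=\chi(u)$. Because $\Theta$ is continuous, $\phi$ extends by a constant across the zeros of $\Theta$. It is then smooth and negative on $Y$, and $\sup\phi>\chi(u_0)$.
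On the open set $\{u>u_0\}$ we have $\phi=-e^{-u/2}$, so that
\[
e^{-u/2}\,\Delta\phi+|\nabla\phi|^2=\tfrac12\,e^{-u}\,\Delta u\geq\frac1A
\]
by Lemma~\ref{Lem:Ineq}.
The points $a_k$ of Theorem~\ref{Thm:OY} lie in this set for large $k$, and $0<e^{-u/2}<e^{-u_0/2}$ there. The left-hand side thus has upper limit at most $0$ along $(a_k)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main1}]
The first assertion is Proposition~\ref{Pr:Pencil}. Let $z\neq0$, so that $\pi_z$ has a hyperbolic pair by Proposition~\ref{Pr:Pairs}.

A Poisson map from $(\CC^{2N},\omega_0)$ would produce a hyperbolic pair for $\pi_0$, by Lemma~\ref{Lem:Pull}. This contradicts Theorem~\ref{Thm:Liouville} for the Euclidean metric.
Symplectomorphisms are Poisson maps, and so is the projection of a product onto a factor. This gives the rest of (1).

The first sentence of (2) is Theorem~\ref{Thm:Liouville} for $P=\pi_z$. A hyperk\"ahler metric is Ricci-flat and its holomorphic symplectic form is parallel, so the norm of the corresponding bivector is constant. This gives the second sentence.
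\end{proof}

The local estimate bounds the size of Darboux charts. We state this for the simplest example.

\begin{corollary}
Let $F$ be a holomorphic map from the ball of radius $R$ about $0$ in $\CC^4$ to $\CC^4$, which pulls back the form \eqref{Eq:Simplest} to $\omega_0$. If $F(0)=(x_1,y_1,x_2,y_2)$, then
\[
|t|\,\rho(x_1)\,\rho(x_2)\,R^2\leq16\,.
\]
\end{corollary}
\begin{proof}
Here $(F^\ast x_1,F^\ast x_2)$ is a hyperbolic pair with $G=-t$. Apply Proposition~\ref{Pr:Local} to smaller closed balls, with $m=4$ and $A=1$.
\end{proof}

\begin{remark}
By Theorem~\ref{Thm:Liouville}, none of the forms $\omega+t\varpi$ with $t\neq0$ in Proposition~\ref{Pr:Prod} comes from a complete hyperk\"ahler metric. This holds even if $\omega$ does, as for a product of two smooth affine quiver varieties \cite{Nak}.
\end{remark}

\begin{remark}
Our argument needs two distinct roots. It does not decide whether $\omega_z$ is exotic for $H_i=x_i^2y_i$, although these flows are incomplete too.
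\end{remark}

\section{Application to the classification of the exotic forms} \label{S:Class}

\subsection{Algebraicity} \label{ss:Alg}

\begin{proposition} \label{Pr:Alg}
On a quasi-projective Poisson variety $(Y,P)$, both functions of a hyperbolic pair are regular.
\end{proposition}
\begin{proof}
Let $\overline Y$ be a smooth projective compactification whose boundary $E$ is a divisor, and let $m=\dim Y$. We first show that $QG^3$ is meromorphic along $E$.

Fix a point of $E$. Since $P$ is algebraic, we can identify a small neighbourhood of this point with the ball $B(0,2)\subset\CC^m$ in such a way that, for the Euclidean metric and some constants $C,N$,
\[
E=\{g=0\}\,,\qquad g(0)=0\,,\qquad|\dd g|\leq1\,,\qquad|g|^N|P|\leq C\,.
\]
Let $a\in B(0,1)\setminus E$ and $R=|g(a)|/2<1/2$. On the closed ball of centre $a$ and radius $R$, we have $|g|\geq R$, hence $|P|\leq CR^{-N}$.
Proposition~\ref{Pr:Local} gives $\Theta(a)\leq4mC\,R^{-N-2}$.
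By \eqref{Eq:QG}, the function $g^{3N+6}QG^3$ is bounded on $B(0,1)\setminus E$. It extends holomorphically to $B(0,1)$ by Riemann's theorem.

Thus $QG^3$ is meromorphic on $\overline Y$, hence rational. It is holomorphic on the smooth variety $Y$, so it is regular there.
On the nonempty Zariski open set $\{QG^3\neq0\}$, the functions $f_1,f_2$ omit $0$ and $1$. They are rational by Theorem~\ref{Thm:Borel}, and regular because they are holomorphic on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main2}(1)]
By Proposition~\ref{Pr:Pairs}, every coordinate of $M$ is a member of a hyperbolic pair, up to an affine change. Its pullback by a Poisson map is regular by Lemma~\ref{Lem:Pull} and Proposition~\ref{Pr:Alg}.
\end{proof}

\subsection{Degrees}

We can now compare degrees, in the manner of the valuation arguments used for Poisson fields in \cite{GL,HTWZ}. For admissible data of degree $d$, the brackets \eqref{Eq:Br} have degree $2d-2$.

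\begin{proposition} \label{Pr:Deg}
Let $(\Hfat,z)$ be admissible of degree $d$. Let $P$ be a Poisson structure on $\CC^m$ whose coefficients are polynomials of degree at most $D$, and let $F:(\CC^m,P)\to M(\Hfat,z)$ be a holomorphic Poisson map. Then $D\geq2d-2$. If equality holds, $F$ is affine.
\end{proposition}
\begin{proof}
The map $F$ is polynomial by Theorem~\ref{Thm:Main2}(1). It is a submersion, so the degrees $a_i=\deg F^\ast x_i$ and $b_i=\deg F^\ast y_i$ are at least $1$. Put $k_i=\deg q_i$ and $l_i=\deg p_i$.

Pull back \eqref{Eq:Brxx} for some $i\neq j$. The left-hand side has degree at most $D+a_i+a_j-2$. The right-hand side is a product of polynomials in one coordinate each, so its degree is exactly $\sum_{s=i,j}\big(k_sa_s+(l_s-1)b_s\big)$. Therefore
\[
\sum_{s=i,j}\big((k_s-1)a_s+(l_s-1)b_s\big)\leq D-2\,.
\]
As $k_s,l_s\geq2$ and $k_s+l_s=d$, the left-hand side is at least $2d-4$. Equality holds only if $a_s=b_s=1$ for $s=i,j$. Since the pair $i\neq j$ is arbitrary, both claims follow.
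\end{proof}

\subsection{Isomorphisms} \label{ss:Iso}

Write $\CC^{2n}=V_1\oplus\cdots\oplus V_n$, where $V_i$ is the plane with coordinates $x_i,y_i$. These planes can be recovered from $\omega_z$ and the affine structure.

\begin{lemma} \label{Lem:Planes}
Let $(\Hfat,z)$ be admissible, and let $v,w\in\CC^{2n}$ be linearly independent. The polynomial $\omega_z(v,w)$ is constant if and only if $v$ and $w$ span one of the planes $V_i$.
\end{lemma}
\begin{proof}
Let $\eta_{ij}\in V_i\otimes V_j$, for $i<j$, be the mixed components of $v\wedge w$. Then
\[
\omega_z(v,w)=\omega_0(v,w)+\sum_{i<j}z_{ij}\,(\dd H_i\otimes\dd H_j)(\eta_{ij})\,.
\]
The leading monomials of $\partial_{x_i}H_i$ and $\partial_{y_i}H_i$ are $x_i^{k_i-1}y_i^{l_i}$ and $x_i^{k_i}y_i^{l_i-1}$. So the products of one derivative of $H_i$ and one of $H_j$, over all $i<j$, have pairwise distinct leading monomials of degree $2d-2$. They are therefore linearly independent modulo constants.

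Since all $z_{ij}\neq0$, the polynomial $\omega_z(v,w)$ is constant if and only if $v\wedge w\in\bigoplus_i\bigwedge^2V_i$. An element of this sum has zero exterior square only if it lies in a single summand.
\end{proof}

\begin{lemma} \label{Lem:Affine}
Every affine symplectomorphism $F:M(\Hfat,z)\to M(\Hfat',z')$ between admissible data is elementary.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem:Planes}, the linear part of $F$ maps each $V_i$ onto some $V_{\sigma(i)}$. So the $\sigma(i)$-th component of $F$ is $A_i(x_i,y_i)$ for an invertible affine map $A_i$.
Evaluating $F^\ast\omega_{z'}=\omega_z$ on $\bigwedge^2V_i$ shows that $A_i$ has determinant $1$. Evaluating it on $V_i\otimes V_j$ gives
\[
z'_{\sigma(i)\sigma(j)}\;\dd(H'_{\sigma(i)}\circ A_i)\otimes\dd(H'_{\sigma(j)}\circ A_j)=z_{ij}\;\dd H_i\otimes\dd H_j\,.
\]
This is an equality of nonzero pure tensors in $\Omega^1(V_i)\otimes_\CC\Omega^1(V_j)$. Hence $H'_{\sigma(i)}\circ A_i=c_iH_i+e_i$ for constants $c_i\neq0$ and $e_i$, and $z_{ij}=c_ic_jz'_{\sigma(i)\sigma(j)}$.

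The zero set of $H'_{\sigma(i)}\circ A_i$ contains a line, on which $H_i=-e_i/c_i$. But every line meets $\{H_i=0\}$, because $x_i$ or $y_i$ takes all values on it. Thus $e_i=0$, and \eqref{Eq:Elem} holds.
\end{proof}

\begin{proposition} \label{Pr:Maps}
Let $M$ and $M'$ be given by admissible data on $\CC^{2n}$, of degrees $d\leq d'$. Every holomorphic Poisson map $F:M\times(\CC^{2k},\omega_0)\to M'$ is the projection onto $M$ followed by an elementary map.
\end{proposition}
\begin{proof}
The Poisson structure of the source has degree $2d-2$. By Proposition~\ref{Pr:Deg}, $d=d'$ and $F$ is affine. Write $F(a,s)=La+Ss+c$, with $L$ and $S$ linear. As an affine submersion, $F$ is surjective.

Let $\pi,\pi'$ be the bivectors of $M,M'$. The Poisson condition reads
\[
\pi'(La+Ss+c)=L_\ast\pi(a)+S_\ast\pi_0\,.
\]
The right-hand side does not depend on $s$, so $\pi'$ is invariant under translation by the image of $S$.
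The zero set of the bracket \eqref{Eq:Brxx} for $M'$ is a finite union of hyperplanes. For each of $x_i,y_i,x_j,y_j$, it includes a level set of that coordinate. A connected group of translations preserving the union preserves each hyperplane. Since $i\neq j$ are arbitrary, $S=0$.

Thus $F$ factors through an affine Poisson map $M\to M'$. This map is a symplectomorphism, because the dimensions agree, and Lemma~\ref{Lem:Affine} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main2}(2) and (3)]
Replacing the given symplectomorphism by its inverse if necessary, we may assume $d\leq d'$. This is harmless, as inverses of elementary maps are elementary.
Part (2) is then Proposition~\ref{Pr:Maps} with $k=0$. For (3), compose with the projection onto $M'$ and apply the same proposition.
\end{proof}

\subsection{Automorphisms and moduli} \label{ss:Moduli}

The curve $\{H_i=0\}$ is a grid of $\deg q_i$ vertical and $\deg p_i$ horizontal lines. By \eqref{Eq:Elem}, the map $A_i$ sends this grid onto that of $H'_{\sigma(i)}$.

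\begin{corollary}
For admissible data, the holomorphic symplectomorphism group of $M(\Hfat,z)$ is finite, and it contains every holomorphic Poisson self-map. In particular, no nonzero holomorphic symplectic vector field is complete, even in real time.
The group is trivial for
\[
H_i=x_i(x_i-1)(x_i-3)\,y_i(y_i-1)\,,\qquad z_{ij}=1\quad(i<j)\,.
\]
\end{corollary}
\begin{proof}
Poisson self-maps are elementary by Proposition~\ref{Pr:Maps}. The nodes of a grid form a finite set which affinely spans the plane, so there are finitely many choices for each $A_i$. The flow of a complete symplectic vector field is a connected subgroup, hence trivial.

In the example, $A_i$ preserves the three vertical lines and the two horizontal lines. It therefore has the form $(x,y)\mapsto(\alpha x+\beta,\alpha^{-1}y+\gamma)$.
The map $x\mapsto\alpha x+\beta$ permutes $\{0,1,3\}$, so it is an isometry. The three mutual distances are distinct, so it is the identity. Then $\gamma=0$ and $c_i=1$.
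Finally, $z_{\sigma(i)\sigma(j)}=z_{ij}$ says that $\sigma$ is increasing, so $\sigma$ is the identity.
\end{proof}

\begin{corollary}
Fix $n\geq2$ and $r\geq1$. For pairwise distinct $t_1,\ldots,t_r\in\CC\setminus\{0,1\}$, let $M_t$ be given by
\[
H_i=x_i(x_i-1)(x_i-t_1)\cdots(x_i-t_r)\,y_i(y_i-1)\,,\qquad z_{ij}=1\quad(i<j)\,.
\]
Each holomorphic isomorphism class occurs at most $(r+2)!$ times in this $r$-dimensional family. The same holds after taking the product with any $(\CC^{2k},\omega_0)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{Thm:Main2}(2) and (3), an isomorphism between $M_t$ and $M_{t'}$, or between their stabilizations, gives an affine map between their grids. It sends vertical lines to vertical lines, since $r+2>2$.
So an affine map of $\CC$ sends $\{0,1,t_1,\ldots,t_r\}$ onto $\{0,1,t'_1,\ldots,t'_r\}$. It is determined by the preimages of $0$ and $1$. Given $t$, this leaves at most $(r+2)(r+1)\,r!$ possibilities for $t'$.
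\end{proof}

These two corollaries complete the proof of Theorem~\ref{Thm:Main2}.

\appendix

\section{Explicit inversion of the pencil} \label{App}

We check that the tensors in \eqref{Eq:Pencil} are inverse to each other. Put $\varpi=\omega_z-\omega$.
Since $X_k(H_i)=\br{H_i,H_k}=0$, we have $\iota_{X_k}\varpi=0$, and so $\iota_{X_k}\omega_z=\dd H_k$.
For a local function $f$, the identity $X_f(H_i)=-X_i(f)$ gives
\[
\iota_{X_f}\varpi=\sum_{i,j}z_{ij}\,X_f(H_i)\,\dd H_j=-\sum_{i,j}z_{ij}\,X_i(f)\,\dd H_j\,.
\]
Hence the vector field
\[
X^z_f:=X_f+\sum_{i,j}z_{ij}\,X_i(f)\,X_j
\]
satisfies $\iota_{X_f^z}\omega_z=\dd f$. Every covector is therefore a contraction of $\omega_z$, so $\omega_z$ is non-degenerate. Its bracket is
\[
\br{f,g}_z=X_g^z(f)=\br{f,g}+\sum_{i,j}z_{ij}\,X_i(g)\,X_j(f)=\br{f,g}-\sum_{i<j}z_{ij}\,(X_i\wedge X_j)(\dd f,\dd g)\,,
\]
which is the bracket of $\pi_z$.

\begin{thebibliography}{99}

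\bibitem{Ah38} L.V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938), 359--364.

\bibitem{Ah73} L.V. Ahlfors, \emph{Conformal invariants: topics in geometric function theory}, McGraw-Hill, 1973.

\bibitem{Be} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983), 755--782.

\bibitem{Bo} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.

\bibitem{BMU} F. Bracci, B. McKay, R. Ugolini, \emph{Hyperbolic contact symplectic lifts}, arXiv:2509.23740.

\bibitem{CG} J. Carlson, P. Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. 95 (1972), 557--584.

\bibitem{Du} J.J. Duistermaat, \emph{On global action-angle coordinates}, Comm. Pure Appl. Math. 33 (1980), 687--706.

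\bibitem{Fa} M. Fairon, \emph{Compatible Poisson structures on multiplicative quiver varieties}, arXiv preprint, October 2023.

\bibitem{FF} M. Fairon, L. Feh\'er, \emph{Integrable multi-Hamiltonian systems from reduction of an extended quasi-Poisson double of $\mathrm{U}(n)$}, Ann. Henri Poincar\'e 24 (2023).

\bibitem{Fo96} F. Forstneri\v{c}, \emph{Actions of $(\RR,+)$ and $(\CC,+)$ on complex manifolds}, Math. Z. 223 (1996), 123--153.

\bibitem{Fo17} F. Forstneri\v{c}, \emph{Hyperbolic complex contact structures on $\CC^{2n+1}$}, J. Geom. Anal. 27 (2017), arXiv:1607.05010.

\bibitem{Gao} S. Gao, \emph{Counterexamples to the Jacobian conjecture in dimensions greater than two}, arXiv:2608.00222.

\bibitem{GL} K.R. Goodearl, S. Launois, \emph{The Dixmier--Moeglin equivalence and a Gel'fand--Kirillov problem for Poisson polynomial algebras}, Bull. Soc. Math. France 139 (2011), 1--39.

\bibitem{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

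\bibitem{HTWZ} H. Huang, X. Tang, X. Wang, J.J. Zhang, \emph{Poisson valuations}, arXiv preprint, 2023.

\bibitem{LM} J.-H. Lu, V. Mouquin, \emph{Mixed product Poisson structures associated to Poisson Lie groups and Lie bialgebras}, Int. Math. Res. Not. (2017).

\bibitem{Nak} H. Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994), 365--416.

\bibitem{Nam} Y. Namikawa, \emph{Equivalence of symplectic singularities}, Kyoto J. Math. 53 (2013), 483--514.

\bibitem{Om} H. Omori, \emph{Isometric immersions of Riemannian manifolds}, J. Math. Soc. Japan 19 (1967), 205--214.

\bibitem{XZG} C. Xu, Z. Zhuang, H. Guenancia, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, arXiv:2606.02401.

\bibitem{Ya75} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975), 201--228.

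\bibitem{Ya78} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978), 197--203.

\end{thebibliography}

\end{document}
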